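\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hn}{\mathcal{H}^n}
\newcommand{\K}{\mathcal{K}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\graph}{\operatorname{graph}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{The M\"obius Energy Problem for Knotted Submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a minimiser of the M\"obius energy of Kusner and Sullivan in every prime knot type of closed oriented $n$-dimensional submanifolds of $\R^m$, $2\le n<m$. Minimisers are of class $C^{1,\alpha}$. An arbitrary knot type is a finite connected sum of types containing minimisers, and only finitely many types occur below any energy level. For curves, existence and finiteness are theorems of Freedman, He and Wang. The main step is a regularity estimate for a suitable minimising sequence, which is proved before any limit is taken.
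\end{abstract}

\section{Introduction}
\label{sec:1}
The M\"obius energy of closed curves goes back to O'Hara \cite{OHara}. Kusner and Sullivan \cite{KS} extended it to arbitrary dimension and codimension. We fix $2\le n<m$ and $p>n$, and call a compact connected oriented $n$-dimensional $C^1$-submanifold $M\subset\R^m$ without boundary a \emph{knot}. Its energy is
\begin{equation}
\label{eq:E}
E(M):=\int_M\int_M\frac{a(x,y)^p}{|x-y|^{2n}}\,dy\,dx,\qquad a(x,y):=|T_y-S_{e_{xy}}T_x|.
\end{equation}
Here we integrate with respect to $\Hn$, $T_x$ is the unit $n$-vector orienting $M$ at $x$, and $e_{xy}=(x-y)/|x-y|$. For a unit vector $e$, the map $-S_e$ is induced on $n$-vectors by the reflection in the hyperplane orthogonal to $e$.

Geometrically $a^2=2(1-\cos\theta)$, where $\theta$ is the angle at $y$ between $M$ and the oriented round $n$-sphere (or plane) which touches $M$ at $x$ and passes through $y$. Both $\theta$ and the measure $|x-y|^{-2n}dx\,dy$ are M\"obius invariant, hence so is $E$. For $p=2n$ we obtain $2^n$ times the energy of \cite{KS}. For $n=1$ and $p=2$ the same formula gives O'Hara's energy up to normalisation, by the cosine formula of Doyle and Schramm (see \cite{KS}).

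For curves, Freedman, He and Wang \cite{FHW} proved that every prime knot type contains a minimiser and that only finitely many knot types occur below a given energy. These minimisers are smooth by \cite{He}, and the curves of finite energy were characterised in \cite{Blatt}.

Much less is known for $n\ge2$. M\"obius invariant energies were introduced and studied on examples in \cite{KS} and \cite{AS}. For a family closely related to \eqref{eq:E}, K\"afer and von der Mosel \cite{KvdM} showed that suitably flat sets of finite energy are Lipschitz submanifolds, and that fractional Sobolev regularity makes the energy finite. Existence of minimisers and finiteness of isotopy types are known for tangent-point and Menger type energies with exponents above the scale invariant one \cite{SvdM,KSvdM}. There an energy bound is already a $C^{1,\alpha}$-bound. For scale invariant tangent-point energies of curves see \cite{BRSV}. To our knowledge the two theorems of \cite{FHW} have had no counterpart for \eqref{eq:E} in any dimension $n\geq2$, not even for unknotted tori in $\R^3$.

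We now make the problem precise. A \emph{knot type} $\K$ is an isotopy class of knots in $S^m=\R^m\cup\{\infty\}$. It is \emph{trivial} if it contains a round sphere. It is \emph{prime} if it is nontrivial and not the connected sum of two nontrivial types (see Appendix \ref{sec:B}). We put
\[
\beta(\K):=\inf\{E(M):\ M\in\K\}
\]
and call $M\in\K$ a \emph{minimiser} if $E(M)=\beta(\K)$. By Lemma \ref{A_4} smooth knots give the same infimum.

\begin{theorem}
\label{1_1}
Let $2\le n<m$ and $p>n$.
\begin{enumerate}
\item[(i)] Every prime knot type contains a minimiser.
\item[(ii)] Every knot type can be written as $\K=\K_1\#\cdots\#\K_l$, where each $\K_i$ contains a minimiser and $\beta(\K)=\beta(\K_1)+\dots+\beta(\K_l)$.
\item[(iii)] For every $\Lambda<\infty$ only finitely many knot types satisfy $\beta(\K)\le\Lambda$.
\item[(iv)] Every minimiser of energy at most $\Lambda$ is of class $C^{1,\alpha}$, where $\alpha=\alpha(n,m,p,\Lambda)>0$.
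\end{enumerate}
\end{theorem}

\begin{corollary}
\label{1_2}
\begin{enumerate}
\item[(a)] Every isotopy class of embedded tori in $\R^3$, knotted or not, contains a minimiser.
\item[(b)] Let $\mathcal F$ be a nonempty set of knot types such that $\K_1\#\K_2\in\mathcal F$ implies $\K_1\in\mathcal F$ or $\K_2\in\mathcal F$. Then $E$ attains its infimum among all knots whose type is in $\mathcal F$. This applies, for example, to the nontrivially knotted $2$-spheres in $\R^4$ and to the embedded $2$-tori in $\R^m$.
\item[(c)] There is $\varepsilon(n,m,p)>0$ such that every knot of smaller energy is isotopic to a round sphere.
\end{enumerate}
\end{corollary}

\begin{remark}
We do not decide whether composite types contain minimisers, and we prove no regularity beyond $C^{1,\alpha}$. The number of types in (iii) is not estimated effectively.
\end{remark}

We close the introduction with an outline of the proof. A bound on $E$ gives no $C^1$-control, and for $n\ge2$ there is no arclength parametrisation to fall back on. We therefore borrow the strategy which Eichmann \cite{Eichmann} used for the Helfrich energy: regularity is derived first, from minimality alone, and lower semicontinuity is then checked on the resulting graphs. His regularity step is Simon's method of local comparison and hole filling \cite{Simon}. He points out in \cite[Remark 3.2]{Eichmann} that it needs only two-sided bounds on the functional, not its precise form.

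For the nonlocal energy \eqref{eq:E} such bounds have to be found. We obtain an area bound from inversion, as in \cite{FHW}, combined with a degree argument (Lemma \ref{2_1}). An inequality for three points then shows that $E$ controls the critical fractional Sobolev norm of the tangent plane (Lemma \ref{A_3}). This is a geometric relative of the fractional Korn inequality of \cite{ScottMengesha}.

In section \ref{sec:2} we choose a minimising sequence by penalisation, in the spirit of \cite{SU} and \cite{KLL}. Section \ref{sec:3} gives $C^{1,\alpha}$-estimates independent of the penalty. In section \ref{sec:4} we rescale at the smallest scale of regularity, as in \cite{Anderson}, and prove lower semicontinuity together with a splitting of the knot type. The limit may have one end. In section \ref{sec:5} we close it up by the same hole filling argument and prove Theorem \ref{1_1}.

\section{Compactness}
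\label{sec:2}
Submanifolds are always oriented, $n$-dimensional, of class $C^1$ and without boundary, and \eqref{eq:E} is used for all of them. $B_r(x)$ is an open ball in $\R^m$ and $D_r$ an open disc in an $n$-plane. Constants depend on $n,m,p$ and on the number $\Lambda$ in the hypotheses. We put
\[
b(x,y):=|T_x-T_y|,\quad V(x):=\int_M\frac{a(x,y)^p}{|x-y|^{2n}}\,dy,\quad G(x):=\int_M\frac{b(x,y)^p}{|x-y|^{2n}}\,dy,
\]
so that $E(M)=\int_MV$. Let $v^{\perp x}$ be the component of a vector $v$ normal to $T_x$. By \eqref{eq:S} we have $|S_eT_x-T_x|=2|e^{\perp x}|$ for unit vectors $e$. As $S_e$ is an isometric involution, $a$ is symmetric and
\begin{equation}
\label{eq:ab}
\big|a(x,y)-2|e_{xy}^{\perp x}|\big|\le b(x,y),\qquad \big||e^{\perp x}|-|e^{\perp y}|\big|\le b(x,y).
\end{equation}

\begin{lemma}
\label{2_1}
Every knot satisfies $\Hn(M\cap B_r(x_0))\le C(1+E(M))r^n$ for all balls $B_r(x_0)$.
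\end{lemma}
\begin{proof}
Fix $x\in M$ and let $M_x$ be the image of $M\setminus\{x\}$ under $y\mapsto(y-x)/|y-x|^2$. The differential of this map is $|y-x|^{-2}$ times the reflection along $e_{xy}$. Hence $\tilde T:=S_{e_{xy}}T_y$ orients $M_x$, and
\[
\int_{M_x}|\tilde T-T_x|^p=V(x).
\]
Let $\pi$ be the orthogonal projection onto the plane of $T_x$. Writing $M$ as a graph near $x$, we see that $\pi|_{M_x}$ is proper and that each sufficiently distant point has exactly one preimage, with positive Jacobian. So $\pi|_{M_x}$ has degree one, and
\[
\int_{M_x\cap\pi^{-1}(D_R)}\langle\tilde T,T_x\rangle=\omega_nR^n,
\]
where $\omega_n$ is the volume of $D_1$. Unit vectors satisfy $1\le2\langle\tilde T,T_x\rangle+3|\tilde T-T_x|^p$. With $R=1/s$ we obtain
\begin{equation}
\label{eq:cal}
\int_{M\setminus B_s(x)}|y-x|^{-2n}\,dy\le2\omega_ns^{-n}+3V(x).
\end{equation}
Let $\Theta\in[\omega_n,\infty)$ be the supremum of $r^{-n}\Hn(M\cap B_r(x_0))$ over all balls. Choose a ball for which this ratio is at least $\frac34\Theta$. It contains a point $x\in M$ with $V(x)\le CE(M)r^{-n}$. Then \eqref{eq:cal} with $s=r/2$ gives $\frac34\Theta\le2^{-n}\Theta+C(1+E(M))$, and the claim follows.
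\end{proof}

We say that $M$ has \emph{area bound} $\Lambda$ if $\Hn(M\cap B_r(x_0))\le\Lambda r^n$ for all balls. Summing over dyadic shells then yields
\begin{equation}
\label{eq:tail}
\int_{M\setminus B_r(x_0)}|y-x_0|^{-2n}\,dy\le Cr^{-n}.
\end{equation}

Fix a small $\tau=\tau(n,m)>0$. For a submanifold $M$ which is closed in $\R^m$ we define the \emph{graph radius}
\[
\rho(x):=\sup\{r>0:\ a(y,y')+b(y,y')\le\tau\text{ for all }y\ne y'\text{ in }M\cap B_r(x)\},\quad x\in M.
\]
On a knot, $\rho$ is positive, finite and $1$-Lipschitz. Let $r\le\rho(x)$. By \eqref{eq:ab} all chords and tangent vectors of $M\cap B_r(x)$ are almost parallel to $T_x$. The projection onto $x+T_x$ is therefore an injective local diffeomorphism on this set. Since $M$ is closed, its image contains the disc $D_{9r/10}$ about $x$. Thus $M\cap B_r(x)$ is a single graph, with $u(0)=0$ and $|Du|\le2\tau$.

Let $U\subset\R^m$ be open. We say that $M_j\to N$ in $U$ if $N$ is a submanifold which is closed in $U$, each compact subset of $U\setminus N$ is eventually disjoint from $M_j$, and near each point of $N$ the $M_j$ are eventually single graphs which converge to $N$ in $C^1$, with orientation. If the graph radii are locally bounded below and the maps $T$ are locally equicontinuous, then a subsequence converges by the Arzel\`a--Ascoli theorem (cf. \cite{Langer,Breuning}). Area bounds pass to the limit, and Fatou's lemma gives
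\begin{equation}
\label{eq:fatou}
E(N\cap U')\le\liminf_{j\to\infty}E(M_j\cap U')\qquad\text{for open }U'\subset U.
\end{equation}
For knots $M_j\to N$ in $\R^m$ we note two consequences.
\begin{enumerate}
\item[(C1)] If $N$ has a compact component, then $N$ is a knot and $M_j$ is isotopic to $N$ for large $j$. Indeed $M_j$ is connected, so it is a small graph over that component.
\item[(C2)] If $N$ is a plane, then $\rho_j(x_j)\to\infty$ for every bounded sequence $x_j\in M_j$.
\end{enumerate}

Next we define the minimising sequence. For weights $\sigma_0,\sigma_1\ge0$ let
\[
F(M):=E(M)+\int_M\sigma_0+\sigma_1|A|^p,
\]
where $A$ is the second fundamental form. If $\sigma_1>0$ and $M$ is not of class $W^{2,p}$, we put $F(M)=\infty$. An \emph{$F$-minimiser} is a knot which minimises $F$ in its type for some choice of weights, possibly zero. Its dilations are $F$-minimisers for rescaled weights, with the same value of $F$.

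\begin{lemma}
\label{2_2}
For every type $\K$ and every $\eta>0$ there is an $F$-minimiser $M\in\K$ with $F(M)\le\beta(\K)+\eta$.
\end{lemma}
\begin{proof}
By Lemma \ref{A_4} some smooth knot in $\K$ has $E<\beta(\K)+\eta$. Choose $\sigma_0=\sigma_1>0$ so small that it also has $F<\beta(\K)+\eta$, and let $M_j\in\K$ be a minimising sequence for $F$. Morrey's inequality on the graphs gives
\[
b(y,y')\le C'|y-y'|^{1-n/p}\qquad\text{in }M_j\cap B_{\rho_j(x)/2}(x),
\]
with $C'$ independent of $j$ and $x$.

Suppose that $\rho_j(x_j):=\min\rho_j\to0$ along a subsequence. Then $(M_j-x_j)/\rho_j(x_j)$ subconverges in $\R^m$ to a limit on which $T$ is locally constant. The limit is a union of disjoint planes and has finite energy. By Lemma \ref{A_2} it is a single plane, which contradicts (C2).

Hence $\rho_j\ge c>0$. As the $M_j$ are connected and have bounded area, their diameters are bounded. After translations they subconverge to a knot $M\in\K$. The local graph functions also converge weakly in $W^{2,p}$, and $|A|^p$ is convex in their second derivatives. Together with \eqref{eq:fatou} this gives $F(M)\le\liminf F(M_j)$.
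\end{proof}

\section{Partial Regularity}
\label{sec:3}
In this section $M$ is a knot or, more generally, a compact set such that $M\setminus\{x_0\}$ is a submanifold. The second case will be needed in section \ref{sec:5}. We take $x_0=0$, write $B_r=B_r(0)$, and define the measure
\[
\lambda:=(V+G+\sigma_0+\sigma_1|A|^p)\,\Hn\lfloor M .
\]

We call $M$ \emph{flat at $(x_0,r)$} if it coincides in $B_{4r}\setminus B_{r/2}$ with the graph of a $C^1$-function $u$ over the annulus $\{r/4<|z|<5r\}$ of an $n$-plane through $x_0$, where $r^{-1}|u|+|Du|\le20\tau$. A knot is flat at $(x,r)$ whenever $x\in M$ and $r\le\rho(x)/6$.

If $M$ is flat at $(x_0,r)$, we define a comparison surface as follows. Let $\Omega:=\{r<|z|<3r\}$, and let $\ell$ be the affine function for which $u-\ell$ and $D(u-\ell)$ have mean zero on $\Omega$. Take a cut-off function $\chi$ with $\chi=0$ on $D_{5r/4}$, $\chi=1$ outside $D_{2r}$ and $|D^i\chi|\le Cr^{-i}$. Put
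\[
v:=\ell+\chi(u-\ell),\qquad M^r:=(M\setminus B_{3r})\cup(\graph v\cap B_{3r}).
\]
We fix $\tau$ so small that $r^{-1}|v|+|Dv|\le\frac1{10}$. Then $M^r$ is a compact submanifold which agrees with $M$ outside $B_{5r/2}$. If $M$ is connected, so is $M^r$, because $M\cap\partial B_{5r/2}$ is connected for $n\ge2$. We call $M^r$ the \emph{capping} of $M$, and we put $\A_r:=M\cap(B_{4r}\setminus B_r)$.

\begin{lemma}
\label{3_1}
Let $M$ have area bound $\Lambda$, let $F(M)<\infty$ and let $M$ be flat at $(x_0,r)$. Then
\[
F(M^r)\le F(M)-\int_{M\cap B_{2r}}(V+\sigma_0+\sigma_1|A|^p)+C\lambda(\A_r).
\]
\end{lemma}
\begin{proof}
We use the seminorm $[\,\cdot\,]$ defined in \eqref{eq:semi}. The graph over $\Omega$ lies in $\A_r$, so $[Du]_\Omega^p\le C\lambda(\A_r)$. The annulus $\Omega$ is connected, and Poincar\'e's inequality gives
\begin{equation}
\label{eq:poinc}
r^{-n}\int_\Omega|D(u-\ell)|^p+r^{-p}|u-\ell|^p\le C[Du]^p_\Omega\le C\lambda(\A_r).
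\end{equation}
We have $D(v-\ell)=\chi D(u-\ell)+(u-\ell)D\chi$, and $\int_{\R^n}\min(1,|h|/r)^p|h|^{-2n}dh=Cr^{-n}$ since $p>n$. The product rule for the seminorm and \eqref{eq:poinc} therefore yield
\begin{equation}
\label{eq:Dv}
[Dv]^p_{D_{3r}}\le C\lambda(\A_r).
\end{equation}

Let $\Sigma:=M^r\cap B_{5r/2}$. We have $\Hn(\Sigma)\le C\Hn(\A_r)$, and if $\sigma_1>0$, Poincar\'e's inequality gives $\int_\Sigma|A|^p\le C\int_{\A_r}|A|^p$. This settles the penalty. For the energy we have
\begin{align*}
E(M)&\ge E(M\setminus B_{5r/2})+\int_{M\cap B_{5r/2}}V,\\
E(M^r)&\le E(M\setminus B_{5r/2})+2\int_\Sigma\int_{M^r}\frac{a(x',y)^p}{|x'-y|^{2n}}\,dy\,dx'.
\end{align*}
It remains to bound the last integral by $C\lambda(\A_r)$. For $y$ in the graph of $v$ over $D_{3r}$ this follows from Lemma \ref{A_4} and \eqref{eq:Dv}.

All other $y$ lie in $M\setminus B_{3r}$. Let $T_\ell$ be the oriented tangent of $\graph\ell$ and put
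\[
d(x):=|T_x-T_\ell|+r^{-1}\operatorname{dist}(x,\graph\ell).
\]
Let $x'\in\Sigma$, and let $x$ lie in the graph $\A'$ of $u$ over $\{r<|z|<2r\}$. Both $|x-y|$ and $|x'-y|$ are comparable to $|y|$. Moreover
\begin{align*}
b(x',y)&\le b(x,y)+d(x)+d(x'),\\
|(x'-y)^{\perp y}|&\le|(x-y)^{\perp y}|+Cr\big(d(x)+d(x')+|T_\ell-T_y|\big).
\end{align*}
Hence \eqref{eq:ab} gives
\[
a(x',y)\le C\big(a(x,y)+b(x,y)+d(x)+d(x')\big).
\]
We take the $p$-th power, average over $x\in\A'$ and integrate in $x'$ and $y$. By \eqref{eq:tail} the contribution of these $y$ is at most
\[
C\int_{\A'}(V+G)+Cr^{-n}\int_{\A'}d^p+Cr^{-n}\int_\Sigma d^p,
\]
and by \eqref{eq:poinc} this is at most $C\lambda(\A_r)$.
\end{proof}

\begin{lemma}
\label{3_2}
Let $M$ have area bound $\Lambda$ and let $F(M)\le\Lambda$. Assume that $\Hn(M\cap B_t(x))\ge t^n/\Lambda$ for $x\in M\cap B_{r_0}$ and $t\le r_0$. Assume also that for every $r\le r_0$, $M$ is flat at $(x_0,r)$ and $F(M)\le F(M^r)$. Then there is $\gamma=\gamma(n,m,p,\Lambda)\in(0,1)$ such that
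\[
\lambda(B_r)\le C(r/r_0)^\gamma\qquad\text{for }r\le r_0.
\]
\end{lemma}
\begin{proof}
Lemma \ref{A_3} gives, for $r\le r_0$,
\begin{equation}
\label{eq:korn}
\int_{M\cap B_r}G\le C\int_{M\cap B_{2r}}V+CJ,\qquad J:=\int_{M\cap B_r}\int_M\frac{b(x,y)^p}{(r+|x-y|)^{2n}}\,dy\,dx.
\end{equation}
Since $b\le2$, the area bound gives $J\le C$. In particular $\lambda(B_{r_0})\le C$.

To estimate $J$ more precisely, we use $b(x,y)\le b(x,x')+b(x',y)$ and average over $x'\in\A_r$. We have $\Hn(\A_r)\ge cr^n$, $|x-x'|\le5r$ and $|x'-y|\le5(r+|x-y|)$. With the area bound and \eqref{eq:tail} we obtain
\[
J\le Cr^{-2n}\int_{\A_r}\int_{M\cap B_r}b(x',x)^p\,dx\,dx'+C\int_{\A_r}G\le C\lambda(\A_r).
\]
On the other hand, $F(M)\le F(M^r)$ and Lemma \ref{3_1} give
\[
\int_{M\cap B_{2r}}(V+\sigma_0+\sigma_1|A|^p)\le C\lambda(\A_r).
\]
With \eqref{eq:korn} we arrive at $\lambda(B_r)\le C\lambda(B_{4r}\setminus B_r)$. Filling the hole gives $\lambda(B_r)\le\frac C{C+1}\lambda(B_{4r})$ for $r\le r_0/4$, and iteration proves the lemma.
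\end{proof}

\begin{lemma}
\label{3_3}
Let $M$ be an $F$-minimiser with $F(M)\le\Lambda$. Then there is $\alpha=\alpha(n,m,p,\Lambda)>0$ such that for all $x\in M$
\[
b(y,y')\le C\Big(\frac{|y-y'|}{\rho(x)}\Big)^\alpha\qquad\text{for }y,y'\in M\cap B_{\rho(x)/4}(x).
\]
The constants do not depend on the weights.
\end{lemma}
\begin{proof}
Let $x_0\in M\cap B_{\rho(x)/2}(x)$ and $r_0:=\rho(x)/12$. Then $M$ is a single graph in $B_{6r_0}(x_0)$. This gives flatness and the lower area bound in Lemma \ref{3_2}, and Lemma \ref{2_1} gives the upper one. For $r\le r_0$, linear interpolation between $u$ and $v$ is an isotopy from $M$ to $M^r$. Hence $F(M)\le F(M^r)$, and Lemma \ref{3_2} yields
\[
r^{-2n}\int_{M\cap B_r(x_0)}\int_{M\cap B_r(x_0)}b^p\le C\lambda(B_r(x_0))\le C(r/\rho(x))^\gamma.
\]
Campanato's criterion in graph coordinates gives the claim with $\alpha=\gamma/p$.
\end{proof}

The next lemma shows that the graph radius can only be small where energy concentrates.

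\begin{lemma}
\label{3_4}
There are $\varepsilon_0,c_0>0$, depending on $n,m,p,\Lambda$, with the following property. Let $M$ be an $F$-minimiser with $F(M)\le\Lambda$, and let $x\in M$. If $M\not\subset B_R(x)$ and $\int_{M\cap B_R(x)}V\le\varepsilon_0$, then $\rho(x)\ge c_0R$.
\end{lemma}
\begin{proof}
Otherwise there are such $M_j,x_j,R_j$ for which both the integral and $\rho_j(x_j)/R_j$ tend to zero. Let $y_j$ minimise $\rho_j(y)/(R_j-|y-x_j|)$ over $M_j\cap B_{R_j}(x_j)$, and put $s_j:=R_j-|y_j-x_j|$. Then $\rho_j(y_j)/s_j\to0$, and $\rho_j\ge\rho_j(y_j)/2$ in $B_{s_j/2}(y_j)$.

By Lemma \ref{3_3} the knots $(M_j-y_j)/\rho_j(y_j)$ subconverge in $\R^m$. The limit is nonempty and has energy zero by \eqref{eq:fatou}. By Lemma \ref{A_2} it is a plane or a round sphere. A plane contradicts (C2). For a sphere, (C1) gives $M_j\subset B_{s_j}(y_j)\subset B_{R_j}(x_j)$ for large $j$, which was excluded.
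\end{proof}

\section{Lower Semicontinuity}
\label{sec:4}
To prove existence and finiteness together, we allow the knot type to vary. Let $\K_j$ be types with $\beta(\K_j)\to\beta_\infty<\infty$. Lemma \ref{2_2} provides $F$-minimisers $M_j\in\K_j$ with $F(M_j)\le\beta(\K_j)+1/j$, where the weights depend on $j$. After a dilation and a translation, $\min\rho_j=1$ is attained at a point $x_*$ independent of $j$. By Lemma \ref{3_3} we can pass to a subsequence with
\[
M_j\to N\ \text{ in }\R^m,\qquad V_j\,\Hn\lfloor M_j\to\mu\ \text{ weakly as Radon measures}.
\]
The measure $\mu$ is finite, $x_*\in N$, and by \eqref{eq:fatou}
\[
w:=E(N)\le\beta_\infty.
\]
If $N$ has a compact component, then by (C1) $N\in\K_j$ for large $j$, and $N$ is a minimiser.

From now on we assume that $N$ has no compact component. By (C2), $N$ is not a plane. Lemma \ref{A_2} therefore gives $w>0$. After one more translation of the whole sequence we have $0\notin N$.

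\begin{lemma}
\label{4_1}
For every sequence $R_i\to\infty$, a subsequence of $N/R_i$ converges in $\R^m\setminus\{0\}$ to a plane through the origin.
\end{lemma}
\begin{proof}
If $x\in N$ and $|x|$ is large, the closed ball of radius $|x|/2$ about $x$ misses $x_*$ and has $\mu$-measure less than $\varepsilon_0$. We apply Lemmas \ref{3_4} and \ref{3_3} to $M_j$ at points converging to $x$. In the limit, $N$ has graph radius at least $c|x|$ at $x$, and $T$ satisfies a uniform H\"older estimate at this scale. Hence $N/R_i$ subconverges in $\R^m\setminus\{0\}$ to some $N'$.

Since $E(N\setminus B_R)\to0$ as $R\to\infty$, we have $E(N')=0$. So $N'$ lies in a round sphere or a plane, by Lemma \ref{A_2}. The component of $N$ through $x_*$ is unbounded, hence $N'$ meets every sphere about the origin. Thus $N'$ lies in a plane through the origin. It is open and closed in the punctured plane, which is connected.
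\end{proof}

Let $I$ be the inversion $x\mapsto x/|x|^2$ followed by a linear reflection, so that $I$ is isotopic to the identity of $S^m$. Put
\[
N^*:=I(N)\cup\{0\},\qquad M_j^*:=I(M_j).
\]
Then $N^*$ is compact and $E(N^*)=w$. The $M_j^*$ are uniformly bounded and converge to $N^*\setminus\{0\}$ in $\R^m\setminus\{0\}$. By Lemma \ref{2_1}, $N^*$ has an area bound.

By Lemma \ref{4_1}, $N$ is flat at $(0,R)$ for large $R$, and $N^*$ is flat at $(0,r)$ for small $r$. The scaled $C^1$-norms of the graph functions tend to zero as $R\to\infty$ and $r\to0$. At each such scale $M_j$ and $M_j^*$ are flat for large $j$, and $(M_j^*)^r\to(N^*)^r$ if we cap over the same plane. Cappings at nearby radii are graphs over a common plane where they differ, so they are isotopic. Hence the type
\[
\K':=\text{type of }(N^*)^r
\]
is independent of small $r$.

For large $R$ and $j\ge j(R)$, cutting off the graph function isotopes $M_j$ to a knot which is planar near $\partial B_R$. This knot is a connected sum as in Appendix \ref{sec:B}. Interpolating graphs linearly shows that its summands are isotopic to $M_j^R$ and $(M_j^*)^{1/R}$. Therefore
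\begin{equation}
\label{eq:split}
\K_j=\K'\,\#\,(\text{type of }M_j^R)\qquad\text{for }j\ge j(R).
\end{equation}
The main lemma of this section sharpens \eqref{eq:fatou} by retaining the energy of the second summand.

\begin{lemma}
\label{4_2}
We have $\displaystyle w+\limsup_{R\to\infty}\,\limsup_{j\to\infty}E(M_j^R)\le\beta_\infty$.
\end{lemma}
\begin{proof}
Lemma \ref{3_1} with zero weights gives
\[
E(M_j^R)\le E(M_j)-E(M_j\cap B_{2R})+C\int_{M_j\cap(B_{4R}\setminus B_R)}(V_j+G_j).
\]
By \eqref{eq:fatou}, $\liminf_jE(M_j\cap B_{2R})\ge E(N\cap B_{2R})$, and the right-hand side tends to $w$. It remains to show that the last integral vanishes when $j\to\infty$ and then $R\to\infty$.

Put $U_R:=B_{5R}\setminus B_{R/2}$. Since $\mu$ is finite, $\int_{M_j\cap U_R}V_j$ vanishes in this double limit. For $G_j$ we cover $M_j\cap(B_{4R}\setminus B_R)$ by a bounded number of balls of radius $cR$ in which $M_j$ is a graph, and apply Lemma \ref{A_3} to each. The integral of $G_j$ is then at most
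\[
C\int_{M_j\cap U_R}V_j+C\int_{M_j\cap U_R}\int_{M_j}\frac{b(x,y)^p}{(R+|x-y|)^{2n}}\,dy\,dx.
\]
Fix $K>10$. By Lemma \ref{4_1}, the supremum of $b$ over pairs in $M_j\cap(B_{KR}\setminus B_{R/K})$ vanishes in the double limit. By the area bound and \eqref{eq:tail}, the remaining $y$ contribute at most $CK^{-n}$. Letting $K\to\infty$ finishes the proof.
\end{proof}

\section{Building the minimiser}
\label{sec:5}
We keep the situation of section \ref{sec:4}, in which $N$ has no compact component. Choose $R_j\to\infty$ sufficiently slowly and let $\K_j''$ be the type of $M_j^{R_j}$. Then \eqref{eq:split} and Lemma \ref{4_2} give
\begin{equation}
\label{eq:outer}
\K_j=\K'\#\K_j'',\qquad\limsup_{j\to\infty}\beta(\K_j'')\le\beta_\infty-w.
\end{equation}

\begin{lemma}
\label{5_1}
$N^*$ is a knot of type $\K'$ and a minimiser. Furthermore $\beta(\K_j'')\to\beta_\infty-w$.
\end{lemma}
\begin{proof}
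Lemma \ref{B_1} gives
\begin{equation}
\label{eq:sub}
\beta(\K_j)\le\beta(\K')+\beta(\K_j'').
\end{equation}
With \eqref{eq:outer} we find $w\le\beta(\K')$. Thus $E(N^*)\le E((N^*)^r)$ for all small $r$.

The lower area bound of Lemma \ref{3_2} holds near $0$. For $t\le8|x|$ it follows from the graph representation of $N^*$ near $x$ at scale $|x|$. For $t>8|x|$ the ball $B_t(x)$ contains the flat piece $\A_{t/8}$. So Lemma \ref{3_2} applies to $N^*$ with $x_0=0$ and zero weights, and $\lambda(B_r)\le C'r^\gamma$ for small $r$.

Let $\bar T_r$ be the mean of $T$ over $\A_r$. Then
\[
|\bar T_r-\bar T_s|^p\le C\lambda(B_{4r})\le C'r^\gamma\qquad\text{for }r/2\le s\le r,
\]
so $\bar T_r$ has a limit $T_0$ as $r\to0$. By Lemma \ref{4_1} the oscillation of $T$ on $\A_r$ tends to zero. Hence $T_x\to T_0$ as $x\to0$.

It follows that each small annulus of $N^*$ is a graph over the plane of $T_0$, with slope $o(1)$ and height $o(r)$. Two points near $0$ with the same projection have almost the same norm, so they lie in a common annulus and coincide. Therefore $N^*$ is, near $0$, the graph of one function $u$ with $u(z)=o(|z|)$ and $Du(z)\to0$. This function is $C^1$.

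So $N^*$ is a $C^1$-submanifold, and it is isotopic to its cappings at small radii. Thus $N^*\in\K'$ and $w=\beta(\K')$. The last claim now follows from \eqref{eq:outer} and \eqref{eq:sub}.
\end{proof}

We have shown the following alternative, from which Theorem \ref{1_1} follows.

\begin{lemma}
\label{5_2}
Let $\beta(\K_j)\to\beta_\infty<\infty$. Then along a subsequence one of the following holds.
\begin{enumerate}
\item[(1)] $\K_j$ is independent of $j$ and contains a minimiser.
\item[(2)] $\K_j=\K'\#\K_j''$, where $\K'$ contains a minimiser, $\beta(\K')>0$ and $\beta(\K_j'')\to\beta_\infty-\beta(\K')$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{1_1}]
Part (iv) is Lemma \ref{3_3} with zero weights.

Suppose that (iii) fails. Let $\Lambda_0$ be the infimum of all $\Lambda$ for which infinitely many types satisfy $\beta\le\Lambda$. Then there are pairwise different types $\K_j$ with $\beta(\K_j)\to\Lambda_0$, and they must satisfy (2). Since $\lim\beta(\K_j'')<\Lambda_0$, only finitely many different $\K_j''$ occur. Then only finitely many different $\K_j=\K'\#\K_j''$ occur, a contradiction.

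For (ii) we apply Lemma \ref{5_2} to the constant sequence $\K_j=\K$. In case (1) we are done. In case (2), by (iii), we may assume that $\K_j''=\K''$ is constant. Then
\[
\K=\K'\#\K'',\qquad\beta(\K)=\beta(\K')+\beta(\K''),\qquad\beta(\K'')<\beta(\K).
\]
We repeat the argument with $\K''$. By (iii) the process stops after finitely many steps.

Finally let $\K$ be prime. In case (2) the type $\K'$ is nontrivial, because $\beta(\K')>0$. So $\K''$ is trivial and $\K=\K'$ contains a minimiser. This proves (i).
\end{proof}

\begin{proof}[Proof of Corollary \ref{1_2}]
The genus is additive under connected sums, and $2$-spheres in $S^3$ are unknotted by Alexander's theorem. So every type of tori in $\R^3$ is prime, which gives (a).

For (b), Theorem \ref{1_1} (iii) provides $\K\in\mathcal F$ with least $\beta$. One of its summands in Theorem \ref{1_1} (ii) lies in $\mathcal F$, and a minimiser of that summand has energy at most $\beta(\K)$.

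For (c) we apply (b) to the set of all nontrivial types. The least energy is positive by Lemma \ref{A_2}.
\end{proof}

\appendix
\section{Auxiliary Results}
\label{sec:A}
Let $T$ be a simple unit $n$-vector and $e$ a unit vector, with component $e^\perp$ normal to $T$. Let $\iota_e$ denote interior multiplication by $e$. The reflection along $e$ maps $T$ to $T-2e\wedge\iota_eT$. Splitting $e$ into its tangential and normal parts gives
\begin{equation}
\label{eq:S}
S_eT=T-2|e^\perp|^2T+2e^\perp\wedge\iota_eT,\qquad|S_eT-T|=2|e^\perp|.
\end{equation}

\begin{lemma}[Three point inequality]
\label{A_1}
There is $\varepsilon_1(n,m)>0$ such that distinct points $x,y,z$ of a submanifold with $|x-y|\le\varepsilon|x-z|$ and $\varepsilon\le\varepsilon_1$ satisfy
\[
b(x,y)\le C\big(a(x,y)+a(x,z)+a(y,z)\big)+C\varepsilon\,b(x,z).
\]
\end{lemma}
\begin{proof}
Put $e=e_{xz}$ and $e'=e_{yz}$, and take normal components with respect to $T_z$. We have
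\[
e'=\frac{y-x}{|y-z|}+\frac{|x-z|}{|y-z|}\,e.
\]
For $\varepsilon\le\frac12$ this gives $|e-e'|\le4\varepsilon$ and $|e^\perp-e'^\perp|\le2\varepsilon(|e_{xy}^\perp|+|e^\perp|)$. By \eqref{eq:S} and \eqref{eq:ab},
\begin{align*}
|S_eT_z-S_{e'}T_z|&\le C|e^\perp-e'^\perp|+C|e^\perp||e-e'|\\
&\le C\varepsilon\big(a(x,y)+b(x,y)+a(x,z)+b(x,z)\big).
\end{align*}
Now $b(x,y)\le a(x,z)+|S_eT_z-S_{e'}T_z|+a(y,z)$, and for small $\varepsilon$ the term $C\varepsilon b(x,y)$ is absorbed.
\end{proof}

\begin{lemma}
\label{A_2}
A submanifold of energy zero is an open subset of a round $n$-sphere or of an $n$-plane. The union of two disjoint oriented $n$-planes has infinite energy.
\end{lemma}
\begin{proof}
If $E(M)=0$, then $a\equiv0$. Invert at a point $x\in M$ as in Lemma \ref{2_1}. The image $M_x$ has constant tangent $\tilde T=T_x$, and $a\equiv0$ on $M_x$ by M\"obius invariance. By \eqref{eq:ab} all chords of $M_x$ are parallel to $T_x$. So $M_x$ lies in a plane, and the first claim follows.

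Now let $P_1,P_2$ be disjoint planes with tangents $T_1,T_2$. If $T_1=T_2$, then $a=2|e_{xy}^\perp|>0$ on $P_1\times P_2$. The integrand is invariant under simultaneous translations along the planes, so the energy is infinite.

If $T_1\neq T_2$, take $x\in P_1$ with $R<|x|<2R$ and $y\in P_2$ with $\delta R<|y|<2\delta R$. For a fixed small $\delta$ and large $R$, \eqref{eq:ab} gives $a(x,y)\ge\frac12|T_1-T_2|$. So each large dyadic $R$ contributes at least a fixed positive amount.
\end{proof}

\begin{lemma}[Korn type inequality]
\label{A_3}
Let $M$ be a submanifold with area bound $\Lambda$. Assume that $\Hn(M\cap B_t(x))\ge t^n/\Lambda$ for $x\in M\cap B_r(x_0)$ and $t\le r$. Then
\[
\int_{M\cap B_r(x_0)}G\le C\int_{M\cap B_{2r}(x_0)}V+C\int_{M\cap B_r(x_0)}\int_M\frac{b(x,y)^p}{(r+|x-y|)^{2n}}\,dy\,dx.
\]
\end{lemma}
\begin{proof}
Put
\[
g(x,t):=t^{-2n}\int_{M\cap B_t(x)}b(x,y)^p\,dy,\qquad h(x,t):=t^{-2n}\int_{M\cap B_t(x)}a(x,y)^p\,dy.
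\]
Their integrals over $(0,\infty)$ against $dt/t$ are $G(x)/(2n)$ and $V(x)/(2n)$.

Define $\kappa$ by $\kappa^n=1/(2\Lambda^2)$, and let $L$ be large. For $x\in M\cap B_r(x_0)$ and $t\le r/L$, the shell
\[
Z:=M\cap\big(B_{Lt}(x)\setminus B_{\kappa Lt}(x)\big)
\]
has measure at least $(Lt)^n/(2\Lambda)$. We apply Lemma \ref{A_1} to $y\in M\cap B_t(x)$ and $z\in Z$ with $\varepsilon=1/(\kappa L)$. Taking $p$-th powers, averaging in $z$ and integrating in $y$ gives
\[
g(x,t)\le C_Lh(x,Lt)+C_Lt^{-n}\int_{M\cap B_t(x)}h(y,2Lt)\,dy+C_1L^{n-p}g(x,Lt),
\]
where $C_1$ does not depend on $L$. Since $p>n$, we can fix $L$ with $C_1L^{n-p}\le\frac12$.

Let $\bar g(t):=\int_{M\cap B_r(x_0)}g(x,t)\,dx$. Integration in $x$ and $t$, with the area bound for the middle term, yields for $0<t_1<r/L$
\[
\int_{t_1}^{r/L}\bar g\,\frac{dt}t\le C\int_{M\cap B_{2r}(x_0)}V+\frac12\int_{t_1}^{r}\bar g\,\frac{dt}t.
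\]
The integrals of $\bar g$ are finite, because $b\le2$. We absorb the part over $(t_1,r/L)$ and let $t_1\to0$. Finally $\int_{r/L}^\infty\bar g\,dt/t$ is bounded by a constant times the last term in the claim.
\end{proof}

For a function $f$ on $\Omega\subset\R^n$ we write
\begin{equation}
\label{eq:semi}
[f]_\Omega^p:=\int_\Omega\int_\Omega\frac{|f(z)-f(z')|^p}{|z-z'|^{2n}}\,dz'\,dz.
\end{equation}
This is the seminorm of $W^{n/p,p}(\Omega)$.

\begin{lemma}
\label{A_4}
If $v$ is a $C^1$-function on a disc $D$ with $|Dv|\le1$, then $E(\graph v)\le C[Dv]_D^p$. Smooth knots have finite energy, and every knot of finite energy is a $C^1$-limit of smooth knots with converging energies.
\end{lemma}
\begin{proof}
By \eqref{eq:ab}, at the points over $z,z'\in D$ we have
\begin{equation}
\label{eq:major}
a\le C|Dv(z)-Dv(z')|+C\int_0^1|Dv(z+t(z'-z))-Dv(z)|\,dt.
\end{equation}
By Jensen's inequality and the substitution $z''=z+t(z'-z)$, the norm of the right-hand side in $L^p(|z-z'|^{-2n}dz\,dz')$ is at most $C[Dv]_D$. This proves the first claim. As $p>n$, it also shows that smooth knots have finite energy.

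If $E(M)<\infty$, then Lemmas \ref{2_1} and \ref{A_3} show that the local graph functions satisfy $Du\in W^{n/p,p}$. In one graph we replace $u$ by $u_\delta:=u+\zeta(u*\phi_\delta-u)$, where $\zeta$ is a cut-off function and $\phi_\delta$ a mollifier. Then $Du_\delta\to Du$ uniformly and in $W^{n/p,p}$. The integrands of $E$ converge pointwise, and the majorants \eqref{eq:major} converge in $L^p(|z-z'|^{-2n}dz\,dz')$. Pairs of points at a fixed positive distance cause no difficulty, so the energies converge.

The new knot is smooth where $\zeta=1$ and wherever it was smooth before. Finitely many such steps finish the proof.
\end{proof}

\section{Knot types and connected sums}
\label{sec:B}
We recall the standard facts from differential topology used above. They follow from the isotopy extension theorem and the uniqueness of tubular neighbourhoods (see \cite[Chapters 4 and 8]{Hirsch}).

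Two knots have the same type if an ambient $C^1$-isotopy of $S^m$ carries one to the other, with orientation. Knots which are sufficiently $C^1$-close have the same type, and every type contains smooth knots.

Suppose that a knot $M$ coincides near $\partial B_R(0)$ with an $n$-plane $P$ through the origin. Then $M$ is the \emph{connected sum} of
\[
(M\cap B_R)\cup(P\setminus B_R)\cup\{\infty\}\qquad\text{and}\qquad(M\setminus B_R)\cup(P\cap B_R),
\]
both oriented compatibly with $M$. The type of $M$ depends only on the types of the two summands. The resulting operation $\#$ is associative and commutative, and the trivial type is its unit.

\begin{lemma}
\label{B_1}
All knot types satisfy $\beta(\K_1\#\K_2)\le\beta(\K_1)+\beta(\K_2)$.
\end{lemma}
\begin{proof}
Let $M_i\in\K_i$ be smooth. By Lemma \ref{3_1}, capping at a small radius raises the energy by arbitrarily little. So we may assume that each $M_i$ is planar in some ball.

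Let $R>2$ and let $P$ be an oriented $n$-plane through the origin. After orientation preserving M\"obius transformations, $M_1$ coincides with $P$ outside $B_1$, and $M_2$ coincides with $P$ in $B_R$. Only the position of $M_2$ depends on $R$. The knot
\[
M:=(M_1\cap B_1)\cup(M_2\setminus B_1)
\]
has type $\K_1\#\K_2$. Pairs of points in $B_R$ contribute at most $E(M_1)$ to its energy, and pairs outside $B_1$ contribute at most $E(M_2)$. In all other pairs one point lies in $B_1$ and the other outside $B_R$. By Lemma \ref{2_1} and \eqref{eq:tail} these contribute $O(R^{-n})$. Letting $R\to\infty$ and using Lemma \ref{A_4} proves the claim.
\end{proof}

\end{document}
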